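# Canonically Based Topological Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A locally compact space is determined by a countable *abstract basis*, which records the inclusions of some of its compact subspaces in some of its open ones. We show that every topological manifold has a canonical abstract basis, which can be found in a Borel way. Homeomorphism of $n$-manifolds, compact or not, is therefore classifiable by countable structures, and is Borel bireducible with graph isomorphism, for every $n\ge2$. This was known for $n\le3$, by triangulation. We also characterise the abstract bases of manifolds by an interpolation rule for finite matrices. As a result, being an $n$-manifold is an arithmetical property of a computably based space, and the copies of any closed $n$-manifold in the Hilbert cube form a $\mathbf\Pi^0_3$-complete set.

**Contents.** Introduction · 1. Bases and matrices · 2. Tools from geometric topology · 3. Maps with small fibres · 4. From matrices to charts · 5. Recognising manifolds · 6. A countable pseudogroup · 7. The canonical basis

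## Introduction

A *topological manifold* is a space that has Euclidean charts, but comes with no preferred ones. In this paper we ask how hard it is to tell that a space is a manifold, and how hard it is to tell two manifolds apart.

Both questions have been studied in low dimensions, where manifolds can be triangulated. Harrison-Trainor and Melnikov [HM24] found arithmetical atlases and triangulations for computable closed surfaces. Bergfalk and Smythe [BS25] showed that homeomorphism of surfaces is exactly as complicated as isomorphism of countable graphs, and Iannella and Weinstein [IW] did this in dimensions 2 and 3. From dimension 4 onwards, PL structures need neither exist nor be unique. As far as we know, the corresponding problems have remained open there.

Our method comes from Taylor's account of locally compact spaces [Tay06]. He replaces a space by codes for pairs $U\subset K$ of open and compact subspaces, with the relation "$K^a\subset U^b$" between them. He replaces a continuous function by its *matrix* "$fK^a\subset V$". We use finite matrices to find charts, and then use the system of codes itself as the invariant.

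For every $n\ge2$ we shall prove that

(a) a space is an $n$-manifold iff a certain predicate on its finite matrices satisfies a covering and an interpolation rule (Section 4);

(b) for computably based spaces this property is $\Pi^0_4$, and that bound is exact when $n\ge5$ (Section 5);

(c) among compact metric spaces, the closed $n$-manifolds form a $\mathbf\Pi^0_3$-complete set, as does each of their homeomorphism types (Section 5);

(d) there is a *countable* family $\Gamma$ of transition maps such that every $n$-manifold has a $\Gamma$-structure, unique up to isomorphism (Section 6); and

(e) homeomorphism of $n$-manifolds is Borel bireducible with isomorphism of countable graphs (Section 7).

The last of these is the main result. It fails for some neighbouring problems. Countable structures classify neither compact metric spaces up to homeomorphism [Zie16] nor complex manifolds of dimension at least 2 up to biholomorphism [HK00].

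The geometric input consists of two deep theorems, which we state in Section 2. If your manifolds are already equipped with atlases, you may pass from Theorem 2.1 straight to Section 6.

## 1. Bases and matrices

Throughout, a *space* is second countable, locally compact and Hausdorff, and we give it a compatible metric when we need one. The dimension $n\ge2$ is fixed. Manifolds are non-empty and have no boundary, but need not be connected. An *embedding* of one $n$-manifold in another is a continuous injection, so it is open by invariance of domain.

**Definition 1.1.** A ***basis*** for a space $X$ consists of a countable set $N$ of codes, with a constant $0$ and a binary operation $+$, and subspaces $U^a\subset K^a$ for $a\in N$, such that

(a) $U^a$ is open and $K^a$ is compact;

(b) $U^0=K^0=\emptyset$, $\ U^{a+b}=U^a\cup U^b$ and $K^{a+b}=K^a\cup K^b$;

(c) whenever $x\in O$ with $O$ open, there is a code with $x\in U^a\subset K^a\subset O$.

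By (b), the point in (c) may be replaced with a compact subspace. We write
$$a\prec b\ \text{ for }\ K^a\subset U^b,\qquad a\perp b\ \text{ for }\ K^a\cap K^b=\emptyset .$$
The countable structure $(N,0,+,\prec,\perp)$ is the ***abstract basis***. It is ***computable*** if $N=\mathbb N$, the operation is computable and both relations are recursively enumerable.

This is adapted from [Tay06, §1], which builds on [JS96]. We have omitted intersections, and added $\perp$ because our spaces are Hausdorff. The reconstruction of the space in [Tay06, §§14–15] then takes a simple form.

**Proposition 1.2.** *Spaces with isomorphic abstract bases are homeomorphic.*

*Proof.* Let $X$ and $X'$ share the same abstract basis, and for $x\in X$ put $F=\{a\mid x\in U^a\}$. Any two members of $F$ lie $\prec$-above a third, and none satisfies $a\prec0$. By compactness, $\bigcap_F K'^a=\bigcap_F U'^a$ is non-empty.

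Suppose that it contains two points, and put them in $U'^b$ and $U'^{b'}$ with $b\perp b'$. Then $x$ lies outside one of $K^b$ and $K^{b'}$, say the first. So $a\perp b$ for some $a\in F$, although $K'^a$ meets $K'^b$.

We therefore have a function $f:X\to X'$ with $fU^a\subset U'^a$ for all $a$, and likewise $f':X'\to X$. Each composite keeps a point inside all of its basic neighbourhoods, so is the identity. Hence $fU^a=U'^a$. □

**Example 1.3.** Let $\mathcal K$ be the space of non-empty compact subsets of the Hilbert cube $Q=[-1,1]^{\mathbb N}$, with the Hausdorff metric. By one-point compactification, every space is homeomorphic to $X_Z=Z\setminus\{0\}$ for some $Z\in\mathcal K$.

As codes we take finite sets of rational balls in $Q$ whose closures miss $0$. Let $\hat U^a$ be the union of the balls and $\hat K^a$ its closure, and put $U^a=Z\cap\hat U^a$ and $K^a=Z\cap\hat K^a$. Each statement $a\prec b$ or $a\perp b$ says that $Z$ misses a certain compact set, so it defines an *open* subset of $\mathcal K$. When we are only concerned with compact spaces, we use $Z$ itself and allow all rational balls.

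**Definition 1.4.** Put $\mathcal M_n=\{Z\in\mathcal K\mid X_Z\text{ is an }n\text{-manifold}\}$. An equivalence relation is ***Borel reducible*** to another if it is the inverse image of the latter under a Borel map. It is ***classifiable by countable structures*** if it is Borel reducible to isomorphism of structures on $\mathbb N$ for some countable language. Every such isomorphism relation reduces to that of graphs.

Now we turn to maps. The matrices of [Tay06, §16] describe functions completely, whereas ours are finite fragments of such descriptions.

**Definition 1.5.** A ***box*** is a product of $n$ bounded non-empty open intervals with rational endpoints, and a ***figure*** is a finite union of boxes. A ***matrix*** is a finite set $c$ of entries $(a,V)$, where $a$ is a code and $V$ a box. We say that

(a) $c$ is ***over*** $b$ if $a\prec b$ for every entry;

(b) a map $f$ ***obeys*** $c$ if, for every entry, it is defined on $K^a$ and $fK^a\subset V$;

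(c) $c$ is ***consistent*** if $a\perp a'$ for all entries $(a,V)$ and $(a',V')$ with $V\cap V'=\emptyset$.

For open $O\subset\mathbb R^n$, the formal inverse image $c[O]$ is the sum of the codes $a$ in those entries $(a,V)$ for which $\overline V\subset O$. The matrix ***separates*** $a$ from $a'$ if $a\prec c[O]$ and $a'\prec c[O']$ for some disjoint figures $O$ and $O'$.

If $f$ obeys $c$ then plainly $c$ is consistent and $fU^{c[O]}\subset O$.

**Lemma 1.6.** *Every consistent matrix is obeyed by a continuous map $X\to\mathbb R^n$.*

*Proof.* Finitely many boxes that meet in pairs have a common point. So for each $x$ we may choose $v_x$ that lies in $V$ for every entry $(a,V)$ with $x\in K^a$. Let $O_x$ be the complement of the $K^a$ in the remaining entries. Take a partition of unity $(\lambda_x)$ subordinate to the $O_x$, and put $g=\sum\lambda_xv_x$. If $y\in K^a$ and $\lambda_x(y)>0$ then $x\in K^a$, so $v_x\in V$. Hence $g(y)\in V$ by convexity. □

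**Lemma 1.7.** *Let a continuous map $f:U^b\to\mathbb R^n$ obey a matrix $c$ over $b$. Let $L\subset U^b$ be compact, with $fL\subset O$ open. Then $f$ obeys some $c'\supset c$ over $b$ with $L\subset U^{c'[O]}$. The entries that cover $L$ may have boxes as small as we please.*

*Proof.* For $x\in L$, choose a small box with $fx\in V\subset\overline V\subset O$ and a code with $x\in U^a\subset K^a\subset f^{-1}V$. Finitely many of these $U^a$ cover $L$. □

## 2. Tools from geometric topology

The first tool is the usual extension form of the deformation theorem of Edwards and Kirby [EK71, Theorem 5.1]. It holds in every dimension.

**Theorem 2.1.** *Let $C\subset O\subset W$, where $W$ is a manifold, $O$ is open and $C$ is compact. For every $\epsilon>0$ there is $\delta>0$ with the following property. Any embedding $O\to W$ that moves points by less than $\delta$ agrees on $C$ with a compactly supported homeomorphism of $W$ that moves points by less than $\epsilon$.* □

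For the second, call $r:Y\to M$ a ***$\delta$-equivalence*** if there are $s:M\to Y$ and homotopies $rs\simeq\mathrm{id}$ and $sr\simeq\mathrm{id}$ whose tracks have diameter less than $\delta$ in $M$. The tracks of the second homotopy are measured after applying $r$.

**Theorem 2.2** ($\alpha$-approximation). *For any closed $n$-manifold $M$ and $\epsilon>0$, there is $\delta>0$ such that every $\delta$-equivalence from a closed $n$-manifold to $M$ is within $\epsilon$ of a homeomorphism.* □

This is due to Chapman and Ferry [CF79] for $n\ge5$, and to Au [Au90] and Ferry and Weinberger [FW91] for $n=4$. Jakobsche [Jak83, Jak88] proved it for $n=2,3$, the latter case using the Poincaré conjecture, since proved by Perelman.

We shall verify its hypothesis by means of two standard arguments from the theory of cell-like maps, *cf.* [Lac77, Fer79].

**Lemma 2.3.** *Let $r_k:Y_k\to M$ be continuous surjections between closed $n$-manifolds. Suppose that every neighbourhood $U$ of a point of $M$ contains another, $V$, such that $r_k^{-1}V$ is null-homotopic in $r_k^{-1}U$ for all large $k$. Then, for large $k$, there are homeomorphisms $H_k:Y_k\to M$ with $d(H_k,r_k)\to0$.*

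*Proof.* By compactness, for each $\epsilon$ there is $\eta$ such that, for large $k$, the inverse image of any set of diameter less than $\eta$ contracts in that of a set of diameter less than $\epsilon$.

Applying this $n+1$ times, over the skeleta of a fine triangulation, gives a lifting property. For each $\epsilon$ there is $\eta$ such that the following holds for large $k$. Let $u:P\to M$ be a map on a finite polyhedron of dimension at most $n+1$. Then any lift of $u$ through $r_k$ to within $\eta$, given on a subpolyhedron, extends to a lift on $P$ to within $\epsilon$.

A closed $n$-manifold is dominated by finite $n$-dimensional polyhedra, with arbitrarily small homotopies. Lifting such dominations of $M$ gives $s_k:M\to Y_k$ with $r_ks_k\to\mathrm{id}$. As $M$ is an ANR, these composites are homotopic to the identity by homotopies whose size tends to $0$.

Now let $j:P\to Y_k$ be a fine domination. On $P\times[0,1]$, lift the stationary homotopy at $r_kj$, starting from $j$ and $s_kr_kj$ at the two ends. This gives $s_kr_k\simeq\mathrm{id}$ with tracks that are small in $M$. So $r_k$ is a $\delta_k$-equivalence with $\delta_k\to0$, and Theorem 2.2 applies. □

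**Lemma 2.4.** *Call an inclusion of $n$-manifolds* ***mild*** *if it lands in one path component, kills every loop, and is zero on $H_i(-;\mathbb Z)$ for $i>0$. Then any composite of $2^n$ mild inclusions is null-homotopic.*

*Proof.* Up to homotopy, a mild inclusion factors through a simply connected CW complex: join the components of its source by a tree and attach 2-cells.

Suppose that every composite of $\ell$ mild inclusions factors through an $(i-1)$-connected complex, where $i\ge2$. Then a composite of $2\ell+1$ factors through a map $P\to P'$ of such complexes that is zero on $H_i$. By the Hurewicz theorem it is zero on $\pi_i$. It therefore extends over an $i$-connected complex, obtained by attaching cells to $P$.

So $2^n$ inclusions factor through an $n$-connected complex. Any map from an $n$-manifold to such a complex is null-homotopic. □

## 3. Maps with small fibres

A finite matrix can force a map to have small fibres, but not to be injective. In this section we show that, on a manifold, the difference can be repaired.

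For closed manifolds this is Ferry's theorem [Fer79], and the degree arguments below follow the classical pattern. We give them because we also need a local version, in all dimensions. We shall deduce it from Theorem 2.2 for the sphere.

**Notation 3.1.** A ***$\delta$-map*** is a continuous map on a compact metric space whose fibres have diameter less than $\delta$. We write $B_t$ for the closed ball of radius $t$ about $0$ in $\mathbb R^n$.

**Lemma 3.2.** *If $g$ is a $\delta$-map on a compact $K\subset\mathbb R^m$, there is a continuous $r:gK\to\mathbb R^m$ with $|rgx-x|<\delta$ for all $x$.*

*Proof.* Cover $gK$ by finitely many non-empty open sets whose inverse images have diameter less than $\delta$. Choose a point in each inverse image, and average these points using a partition of unity. □

**Lemma 3.3.** *Let $g:B_1\to Y$ be a $\delta$-map into an $n$-manifold, with $\delta<\frac12$. Let $\Omega$ be the component of $Y\setminus g(\partial B_1)$ that contains $gB_{1-\delta}$. Then $\Omega\subset gB_1$, $\ \Omega$ is orientable, and the proper map $g^{-1}\Omega\to\Omega$ has degree $\pm1$.*

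*Proof.* Put $A=gB_1\setminus\Omega$. The composite
$$(B_1,\partial B_1)\xrightarrow{\ g\ }(gB_1,A)\xrightarrow{\ r\ }(\mathbb R^n,\mathbb R^n\setminus0)$$
is homotopic to the inclusion. So, in integral Čech cohomology,
$$g^*:H^n_c(gB_1\cap\Omega)=\check H^n(gB_1,A)\longrightarrow H^n(B_1,\partial B_1)=\mathbb Z$$
is surjective.

A closed proper subset of a connected $n$-manifold has $H^n_c=0$, so $\Omega\subset gB_1$. The group $H^n_c(\Omega)$ is $\mathbb Z$ or $\mathbb Z/2$, according as $\Omega$ is orientable or not. Hence it is $\mathbb Z$, and $g^*$, which is multiplication by the degree, is invertible. □

For open $U\subset B_1$, write $U^g=\{y\in\Omega\mid g^{-1}y\subset U\}$. This is open in $Y$.

**Lemma 3.4.** *In this situation, let $U\subset B_{1-\delta}$ be open and simply connected, and let $U'$ be open and contain its $\delta$-neighbourhood. Then $U^g\subset gU\subset U'^g$, and every loop in $U^g$ contracts in $U'^g$. If $U$ is a ball, the inclusion $U^g\subset U'^g$ is mild.*

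*Proof.* The inclusions are immediate, and $gU$ is path connected. Let $p$ be the universal covering of the component of $U'^g$ that contains $gU$, and let $\tilde g$ be a lift of $g|U$.

Consider a component $O$ of $U^g$ and a point $y\in O$. All components of $p^{-1}O$ cover $O$ with the same number $m\le\infty$ of sheets. The map $\tilde g:g^{-1}O\to p^{-1}O$ is proper, so its local degree is constant on each of these components. The degree of $g$ at $y$ is the sum of those of $\tilde g$ at the points of $p^{-1}y$. Only finitely many of them are non-zero, as $g^{-1}y$ is compact. Since the sum is $\pm1$, we have $m=1$. This says that loops in $O$ contract in $U'^g$.

By Poincaré duality, the map $g^{-1}(U^g)\to U^g$ of degree $\pm1$ is surjective on homology. Its composite with the inclusion in $U'^g$ factors through $U$. If $U$ is a ball, that inclusion is therefore zero on $H_i$ for $i>0$. □

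**Corollary 3.5.** *Let $U\subsetneq U'$ be concentric open balls with closures inside $\operatorname{int}B_1$. For small enough $\delta$, independently of $g$ and $Y$, the inclusion $gU\subset gU'$ is null-homotopic.*

*Proof.* Interpolate $2^n+1$ more balls and use Lemmas 3.4 and 2.4. □

**Definition 3.6.** Let $g_k$ be $\delta_k$-maps on a compact subspace $K$ of a manifold, with $\delta_k\to0$. Maps $h_k$, defined for large $k$ on a fixed set $U\subset K$, ***follow*** the $g_k$ if there are $\epsilon_k\to0$ such that each $h_k(x)$ is of the form $g_k(x')$ with $d(x,x')<\epsilon_k$.

If $h_k$ and $h'_k$ both follow $g_k$, then $h_kx=h'_ky$ forces $d(x,y)$ to be small, uniformly as $k\to\infty$.

**Proposition 3.7** (Ferry). *Let $M$ be a closed $n$-manifold and $g_k:M\to Y_k$ be $\delta_k$-maps into $n$-manifolds, with $\delta_k\to0$. For large $k$, the image $g_kM$ is a union of components of $Y_k$, and there are homeomorphisms $M\to g_kM$ that follow the $g_k$.*

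*Proof.* By Lemma 3.3, applied in finitely many charts, $g_kM$ is open. Embed $M$ as a neighbourhood retract in some $\mathbb R^m$. Lemma 3.2 then gives $r_k:g_kM\to M$ with $r_kg_k\to\mathrm{id}$. For large $k$ this composite is homotopic to the identity, so $r_k$ is surjective.

Given four nested concentric balls $V\subset U\subset U'\subset V'$ of distinct radii in a chart, for large $k$ we have
$$r_k^{-1}V\subset g_kU\subset g_kU'\subset r_k^{-1}V'.$$
So Corollary 3.5 and Lemma 2.3 provide homeomorphisms $H_k$ with $d(H_k,r_k)\to0$. If $H_k^{-1}x=g_kx'$ then $x$ is close to $r_kg_kx'$, and so to $x'$. □

For the local version, we collapse everything outside a ball to a point. The work lies in checking the hypothesis of Lemma 2.3 at that point.

**Lemma 3.8.** *Let $g_k:B_1\to\mathbb R^n$ be $\delta_k$-maps, with $\delta_k\to0$. Then there are embeddings $\operatorname{int}B_{1/4}\to\mathbb R^n$ that follow them.*

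*Proof.* Let $q:\mathbb R^n\to M$ collapse the complement of $\operatorname{int}B_{1/2}$ to a point $*$, so $M$ is a sphere. With $r_k$ from Lemma 3.2, define
$$F_k:S^n=\mathbb R^n\cup\{\infty\}\longrightarrow M$$
to be $qr_k$ on $g_kB_1$ and $*$ elsewhere. For large $k$ this is continuous, because the compact set $r_k^{-1}B_{1/2}$ lies in the open set $\Omega\subset g_kB_1$. It is surjective, because $r_kg_k$ is close to the identity.

At points other than $*$, the hypothesis of Lemma 2.3 holds as in the previous proof. For $*$, put $C_t=S^n\setminus g_kB_t$. If $0<s<t<\frac12$ then, for large $k$,
$$F_k^{-1}(M\setminus qB_t)\subset C_s\quad\text{and}\quad C_t\subset F_k^{-1}(M\setminus qB_s).$$
By Lemma 2.4, it is therefore enough to show that $C_t\subset C_s$ is mild for large $k$.

The inclusion $g_kB_s\subset g_kB_t$ is null-homotopic by Corollary 3.5. By Alexander duality, $C_t\subset C_s$ is zero on reduced homology, including that in degree $0$.

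It remains to consider loops. For $n=2$, the components of $C_t$ are simply connected, since $g_kB_t$ is a continuum.

For $n\ge3$, the shell $U=\operatorname{int}B_{1/2}\setminus B_t$ is simply connected. Fill a loop in $C_t$ with a map $\phi:D^2\to S^n$. The compact set $\phi^{-1}(g_kB_t)$ has a compact surface neighbourhood in $\operatorname{int}D^2$ that $\phi$ maps into $(\operatorname{int}B_{1/2})^{g_k}$. The outermost boundary curves of this surface bound disjoint discs, outside which $\phi$ takes values in $C_t$. These curves map into $U^{g_k}$. By Lemma 3.4 they contract in $(\operatorname{int}B_{3/4}\setminus B_s)^{g_k}\subset C_s$. Replacing $\phi$ on the discs contracts the given loop in $C_s$.

Lemma 2.3 now gives homeomorphisms $H_k$ with $d(H_k,F_k)\to0$. Put $h_k=H_k^{-1}q$ on $\operatorname{int}B_{1/4}$. Then $F_kh_kx$ is close to $qx$, so $h_kx=g_kx'$ for some $x'$ close to $x$. □

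**Proposition 3.9.** *Let $K$ be a compact subspace of an $n$-manifold and $g_k:K\to\mathbb R^n$ be $\delta_k$-maps, with $\delta_k\to0$. Then every compact $L\subset\operatorname{int}K$ has an open neighbourhood on which there are embeddings that follow the $g_k$.*

*Proof.* Each point of $L$ has such a neighbourhood, by Lemma 3.8. So let embeddings $h_k$ and $h'_k$ follow $g_k$ on open sets $U$ and $U'$, and let $A\subset U$ and $A'\subset U'$ be compact. It suffices to treat $A\cup A'$.

First we claim that, for compact $E\subset U$, we have $g_kE\subset h_kU$ for large $k$. Choose an open $U_0\supset E$ with compact closure in $U$. Cover $E$ by finitely many connected open sets $D$ with closures in $U_0$. For large $k$, the connected set $g_kD$ meets $h_kU_0$ but misses its frontier $h_k(\partial U_0)$. So it lies inside $h_kU_0$, as claimed.

Take compact neighbourhoods $A_1\subset U$ of $A$ and $A_1'\subset U'$ of $A'$. Take an open $O\supset A_1\cap A_1'$ with compact closure in $U\cap U'$. By the claim, $h'_kO\subset h_kU$ for large $k$. The embeddings $h_k^{-1}h'_k:O\to U$ converge uniformly to the inclusion. By Theorem 2.1, they agree on $A_1\cap A'_1$ with homeomorphisms $\Theta_k$ of $U$ that converge uniformly to the identity.

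Hence $h_k\Theta_k$ on $A_1$ and $h'_k$ on $A'_1$ combine into maps that follow the $g_k$. Restrict these to an open neighbourhood of $A\cup A'$ with compact closure in $\operatorname{int}A_1\cup\operatorname{int}A'_1$. For large $k$, two points with the same image are so close that both lie in $A_1$ or both lie in $A_1'$. They are therefore equal. □

## 4. From matrices to charts

Now let $X$ be any space with a basis. We shall build a chart on $U^b$ as the union of an increasing sequence of matrices, each of which carries out one more task.

**Definition 4.1.** Say that $c$ ***hits*** a box $W$ ***from*** $a$ if there is a code $d$ with $d\prec a$ and $d\prec c[W]$ but not $d\prec0$. There are three kinds of ***task*** over $b$.

(a) Given $a\prec b$ and $m\in\mathbb N$, the matrix $c$ *fulfils* this task if $a\prec\sum\{a'\mid(a',V)\in c,\ \operatorname{diam}V<2^{-m}\}$.

(b) Given $a,a'\prec b$ with $a\perp a'$, it fulfils the task if it separates $a$ from $a'$.

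(c) Given $e\prec a\prec b$ and boxes $W'\subset W$, it fulfils the task if it hits $W'$ from $a$.

Tasks (a) and (b) are always ***due***. Task (c) is due at $c$ if
$$a\prec e+c[\mathbb R^n\setminus\overline W]\quad\text{and}\quad c\text{ hits }W\text{ from }a.$$
Both being due and being fulfilled persist when $c$ is enlarged.

**Definition 4.2.** Let $P(b,c)$ be a predicate that holds only when $c$ is a consistent matrix over $b$. It is a ***charting predicate*** if it satisfies

(a) ***covering***: for every $a$ there are $b_1,\dots,b_m$ with $a\prec b_1+\dots+b_m$ and $P(b_i,\emptyset)$ for each $i$;

(b) ***interpolation***: if $P(b,c)$ and a task over $b$ is due at $c$, then some $c'\supset c$ with $P(b,c')$ fulfils it.

**Proposition 4.3.** *A non-empty space that has a charting predicate is an $n$-manifold.*

*Proof.* By covering, it is enough to embed $U^b$ as an open subspace of $\mathbb R^n$ whenever $P(b,\emptyset)$. List the tasks over $b$ so that each occurs infinitely often. By interpolation, build $\emptyset=c_0\subset c_1\subset\cdots$ with $P(b,c_i)$, where $c_{i+1}$ fulfils the $i$th task if that is due at $c_i$.

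For $x\in U^b$, consider the boxes $V$ in entries $(a,V)$ of these matrices with $x\in U^a$. They meet in pairs, by consistency, and include arbitrarily small ones, by (a). So their closures have a unique common point $f(x)$. Then $fU^a\subset\overline V$ for every entry. Hence $f$ is continuous by (a), and injective by (b).

To see that $f$ is open, let $x\in U^e$ with $e\prec a\prec b$. The compact set $f(K^a\setminus U^e)$ misses $f(x)$, so it misses $\overline W$ for some box $W\ni f(x)$. Once task (a) has been fulfilled for $a$ and a large enough $m$, we have
$$K^a\setminus U^e\subset U^{c_i[\mathbb R^n\setminus\overline W]}\quad\text{and}\quad x\in U^{c_i[W]}.$$
From then on, task (c) is due for every $W'\subset W$, so it is eventually fulfilled. Thus $fK^a$ meets every box inside $W$. Being compact, it contains $W$. As $K^a$ may be an arbitrarily small neighbourhood of $x$, the map $f$ is open. □

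**Notation 4.4.** For a matrix $c$ over $b$ in a basis for an $n$-manifold, let $E(b,c)$ say that some embedding of an open neighbourhood of $K^b$ in $\mathbb R^n$ obeys $c$.

**Proposition 4.5.** *In an $n$-manifold, $E$ is a charting predicate.*

*Proof.* Covering is clear. Let the embedding $h$ witness $E(b,c)$. For tasks (a) and (b), Lemma 1.7 provides a suitable extension that $h$ still obeys.

Suppose that task (c) is due. Then $hK^a\cap W=hU^e\cap W$ is closed, open and non-empty in $W$, so it is the whole of $W$. Hence $hx\in W'$ for some $x\in U^e\subset U^a$. By Lemma 1.7, $h$ obeys an extension $c'$ with $x\in U^{c'[W']}$. This hits $W'$ from $a$. □

The predicate $E$ quantifies over embeddings. The purpose of Section 3 was to replace it with one that only quantifies over codes.

**Definition 4.6.** For a matrix $c$ over $b$, let $P_0(b,c)$ say that there are a code $b^+\succ b$ and a matrix $c^+$ over $b^+$ such that

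(a) for each $(a,V)\in c$ there is $(a^+,V)\in c^+$ with $a\prec a^+$; and

(b) for every finite set of pairs $a\perp a'$ with $a,a'\prec b^+$, some consistent matrix $d\supset c^+$ separates all of them.

In any space, this implies that $c$ is consistent.

**Proposition 4.7.** *In an $n$-manifold, $P_0$ is equivalent to $E$.*

*Proof.* Let $h$ witness $E(b,c)$. Choose $b^+\succ b$ with $K^{b^+}$ inside the domain of $h$. For each entry $(a,V)$, choose $a\prec a^+\prec b^+$ with $hK^{a^+}\subset V$. Disjoint compact subspaces of $U^{b^+}$ have images that lie in disjoint figures. So Lemma 1.7 gives the matrices $d$.

Conversely, assume $P_0(b,c)$, and let $K\subset U^{b^+}$ be a compact neighbourhood of $K^b$. Cover $K$ by finitely many $U^a$ with $a\prec b^+$ and $\operatorname{diam}K^a<1/k$. Separate all of the disjoint pairs among these codes by a consistent $d\supset c^+$. By Lemma 1.6, some map $g_k$ obeys $d$, and its restriction to $K$ is a $(3/k)$-map.

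Proposition 3.9 gives embeddings $h_k$ near $K^b$ that follow the $g_k$. For large $k$ and each $(a,V)\in c$, we have $h_kK^a\subset g_kU^{a^+}\subset V$. □

**Theorem 4.8.** *A non-empty space with a basis is an $n$-manifold iff $P_0$ is a charting predicate.* □

**Remark 4.9.** For $n\ge5$, the work of Edwards and Quinn characterises manifolds as the ENR homology manifolds with the disjoint discs property and trivial resolution obstruction [Dav86, Qui87]. That is geometrically much more informative than Theorem 4.8. The advantages of ours are that it includes dimensions 3 and 4, and that its quantifiers can be counted.

## 5. Recognising manifolds

In the next result, $\Sigma^0_1$ may mean either recursively enumerable, for computable bases, or open in $\mathcal K$, for those of Example 1.3.

**Lemma 5.1.** *If $P$ is $\Sigma^0_m$ with $m\ge2$, then its covering and interpolation rules are $\Pi^0_{m+1}$. The predicate $P_0$ is $\Sigma^0_3$.*

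*Proof.* Consistency, separation and being a task are $\Sigma^0_1$. Hitting, being due and being fulfilled are $\Sigma^0_2$. So each rule is a universally quantified implication between $\Sigma^0_m$ statements. Condition (b) of Definition 4.6 is a universally quantified implication between $\Sigma^0_1$ statements, and so is $\Pi^0_2$. □

**Theorem 5.2.** *Being an $n$-manifold is a $\Pi^0_4$ property of a computable basis. When it holds, sequences of matrices that define an atlas can be computed from $\emptyset''$.*

*Proof.* Use Theorem 4.8 and Lemma 5.1. The predicate $P_0$ is recursively enumerable in $\emptyset''$, so this oracle can perform the searches in Proposition 4.3. □

**Proposition 5.3.** *For $n\ge5$, every $\Pi^0_4$ set is many-one reducible to this property.*

*Proof.* Novikov's theorem [CL06] provides the following, uniformly in an index for a recursively enumerable set $R$. There is a computable sequence of closed connected PL $n$-manifolds $S_j$, such that $S_j\cong S^n$ if $j\in R$, and $S_j$ is not simply connected otherwise.

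In a PL sphere, take disjoint $n$-simplices that converge to a point $p$. Replace the $j$th with a copy of $S_j$ minus an open simplex, of diameter at most $2^{-j}$. This can be done in $Q$ with rational vertices, so the resulting compact space $X_R$ has a computable basis, uniformly in $R$.

If $R$ is cofinite then almost all of the inserted pieces are balls, so $X_R$ is a manifold. Otherwise every neighbourhood of $p$ contains a loop that is essential in $X_R$, as we see by collapsing $X_R$ onto some $S_j$. Then $X_R$ is not a manifold.

Cofiniteness is $\Sigma^0_3$-complete, and a countable disjoint union of these spaces supplies one more universal quantifier. □

For the classification we need the Borel form of Theorem 5.2. Write $I_t=[-t,t]^n$.

**Proposition 5.4.** *The set $\mathcal M_n$ is $\mathbf\Pi^0_4$. There are Borel maps $\mathcal M_n\to C(\mathbb R^n,Q)$ that assign embeddings $\varphi_j:\mathbb R^n\to X_Z$, for $j\in\mathbb N$, such that the $\varphi_j(\operatorname{int}I_1)$ cover $X_Z$.*

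*Proof.* The first statement is Theorem 4.8 and Lemma 5.1 again. In Proposition 4.3, always take the first suitable extension in some fixed enumeration. Then the matrices $c_i$ that define $f_b:U^b\to\mathbb R^n$ are Borel functions of $Z$. For $a\prec b$, so is the compact graph
$$\{(x,y)\mid x\in K^a,\ \text{and }y\in\overline V\text{ for every entry }(a',V)\text{ with }x\in U^{a'}\}$$
of $f_b|K^a$.

We can therefore list, in a Borel way, the triples $(b,a,V)$ with $P_0(b,\emptyset)$, $\ a\prec b$ and $\overline V\subset f_bK^a$. For each of them, $f_b^{-1}|\overline V$ is a Borel function of $Z$, since its graph is. Compose it with a fixed homeomorphism $\mathbb R^n\to V$ that takes $I_1$ onto the middle half of $V$. □

For closed manifolds we can save a quantifier, at the cost of effectiveness. Let $\mathcal C_n\subset\mathcal K$ consist of those $Z$ that are themselves closed $n$-manifolds.

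**Definition 5.5.** Call $Z\in\mathcal C_n$ ***$(\epsilon,\delta)$-stable*** if the following holds for all $Y\in\mathcal C_n$. Whenever some map $Z\to Y$ moves points by less than $\delta$ and meets every component, there is a homeomorphism $Z\to Y$ that moves points by less than $\epsilon$.

**Lemma 5.6.** *For each $Z\in\mathcal C_n$ and $\epsilon>0$, there is $\delta>0$ for which $Z$ is $(\epsilon,\delta)$-stable. If $(\epsilon,\delta)$-stable manifolds $Z_k$ converge to $Y\in\mathcal C_n$, then for large $k$ there are homeomorphisms $Z_k\to Y$ that move points by less than $\epsilon$.*

*Proof.* A sequence of counterexamples to the first statement would contradict Proposition 3.7. For the second, restrict to $Z_k$ a retraction of a neighbourhood of $Y$ in $Q$ onto $Y$. □

**Lemma 5.7.** *For each $b$ and $c$, there is an $F_\sigma$ subset of $\mathcal K$ that agrees with $E(b,c)$ on $\mathcal C_n$.*

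*Proof.* Write $Z^a_\epsilon=\{z\in Z\mid d(z,\hat K^a)<\epsilon\}$. Let $S_{\epsilon\delta}$ consist of the $(\epsilon,\delta)$-stable $Z$ for which there is an embedding $f:Z^b_{2\epsilon}\to\mathbb R^n$ with
$$f(Z^a_{2\epsilon}\cap Z^b_{2\epsilon})\subset V\quad\text{for all }(a,V)\in c.$$
By compactness and Lemma 5.6, every $Z\in\mathcal C_n$ that satisfies $E(b,c)$ belongs to $S_{\epsilon\delta}$ for some rational $\epsilon$ and $\delta$.

Conversely, let $Y\in\mathcal C_n$ lie in the closure of $S_{\epsilon\delta}$, and let $c$ be over $b$ in $Y$. By Lemma 5.6 there are $Z\in S_{\epsilon\delta}$ and a homeomorphism $h:Y\to Z$ that moves points by less than $\epsilon$. Then $fh$ embeds $Y^b_\epsilon$ and obeys $c$.

So we take the union of the closures of the $S_{\epsilon\delta}$, and intersect it with the open set on which $c$ is a consistent matrix over $b$. □

**Theorem 5.8.** *The set $\mathcal C_n$ is $\mathbf\Pi^0_3$-complete. So is $[M]=\{Z\in\mathcal K\mid Z\cong M\}$, for every closed $n$-manifold $M$.*

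*Proof.* Let $P$ be the $\mathbf\Sigma^0_2$ predicate from Lemma 5.7. By Propositions 4.3 and 4.5, $Z\in\mathcal C_n$ iff $P$ is a charting predicate for $Z$. This is $\mathbf\Pi^0_3$ by Lemma 5.1.

By Lemma 5.6, $[M]$ is the intersection of $\mathcal C_n$ with an $F_\sigma$ set, namely the union over rational $\delta$ of the closures of the sets of $(1,\delta)$-stable copies of $M$. So it too is $\mathbf\Pi^0_3$.

For hardness we use the set of $\alpha\subset\mathbb N\times\mathbb N$ all of whose rows are finite, which is $\mathbf\Pi^0_3$-complete [Kec95, §23.A].

In the unit ball of a chart $\mathbb R^n\subset M$, choose open balls $D_{jk}$ of diameter at most $2^{-j-k}$, centred on the first axis and with disjoint closures. Arrange that they converge to a point $p_j$ as $k\to\infty$. Let $u_{jk}$ be a continuous function with maximum $1$ that is positive on $D_{jk}$ and zero elsewhere. Let $v$ be the second coordinate vector. Define $e_\alpha:M\to M\times[0,1]\times B_1$ by
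$$e_\alpha(x)=\bigl(x+2^{-j}u_{jk}(x)\,v,\ \ 2^{-j-k}u_{jk}(x),\ \ 2^{-j-k}u_{jk}(x)\,x\bigr)$$
if $x\in D_{jk}$ and $(j,k)\in\alpha$, and by $e_\alpha(x)=(x,0,0)$ otherwise. This function is injective. Embed its target in $Q$ once and for all, and let $Z_\alpha$ be the closure of its image.

Whether or not $(j,k)\in\alpha$, the set $e_\alpha D_{jk}$ lies over the thin slab that $D_{jk}$ determines across the first axis. The faces of this slab miss all of the balls. So $e_\alpha D_{jk}$ is uniformly close to the fixed part $(M\setminus\bigcup D_{jk})\times0\times0$ when $j+k$ is large. Hence $\alpha\mapsto Z_\alpha$ is continuous.

If all rows are finite then $e_\alpha$ is continuous, so $Z_\alpha\cong M$. Suppose instead that row $j$ is infinite. Its fingers $e_\alpha D_{jk}$ are open in $Z_\alpha$, and their frontiers converge to $(p_j,0,0)$. Their tips converge to the different point $(p_j+2^{-j}v,0,0)$, which lies in none of them. So $Z_\alpha$ is not locally connected, and is not a manifold. □

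**Remark 5.9.** Every homeomorphism class in $\mathcal K$ is Borel [Ryl65], but that general fact gives no bound on the level. The exact level was found for finite graphs, such as the circle, in [CDM05]. Notice also that the compact spaces $X_R$ of Proposition 5.3 prevent Theorem 5.8 from being made effective when $n\ge5$.

## 6. A countable pseudogroup

A PL manifold can be described by countable data because it has an atlas whose transition maps are drawn from a fixed countable stock. For the same purpose we now construct a stock that suffices for *all* topological manifolds.

**Definition 6.1.** Let $\Gamma$ be a set of homeomorphisms between open subsets of $\mathbb R^n$ that contains the identity and is closed under inverses and composites. A ***$\Gamma$-map*** is one that agrees near each point with a member of $\Gamma$. A ***$\Gamma$-manifold*** is one equipped with an atlas whose transition maps are $\Gamma$-maps. We define $\Gamma$-maps between $\Gamma$-manifolds by reading them in charts.

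**Lemma 6.2.** *There is a countable $\Gamma$ with the following property. Let $A\subset B\subset\mathbb R^n$ be compact, and let $e$ be an embedding of a neighbourhood of $B$ in $\mathbb R^n$ that is a $\Gamma$-map near $A$. Then there are members of $\Gamma$, defined near $B$, that equal $e$ near $A$ and are arbitrarily close to $e$ on $B$.*

*Proof.* Start with $\Gamma_0=\{\mathrm{id}\}$. Given a countable $\Gamma_m$, consider a figure $D$, finitely many boxes $D_i\subset D$, and members $\gamma_i\in\Gamma_m$ defined on the $D_i$. The continuous injections $\overline D\to\mathbb R^n$ that agree with $\gamma_i$ on $D_i$ for every $i$ form a separable space in the uniform metric. Choose a countable dense subset of it, and restrict its members to $D$.

There are countably many such data. Adjoin all of the chosen maps to $\Gamma_m$, and close under inverses and composites to obtain $\Gamma_{m+1}$.

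Put $\Gamma=\bigcup\Gamma_m$. Given $e$, choose $D\supset B$ with $\overline D$ inside its domain. By compactness, $A$ is covered by finitely many boxes in $D$ on which $e$ agrees with members of a single $\Gamma_m$. So the required approximations belong to $\Gamma_{m+1}$. □

We fix this $\Gamma$ from now on. Its construction used nothing but separability. Theorem 2.1 is what allows us to substitute an approximation for part of a given embedding.

**Lemma 6.3.** *Let $e:W\to W'$ be an embedding of $\Gamma$-manifolds that is a $\Gamma$-map near a compact set $A$, and let $B\subset W$ be compact. Then there is a compactly supported homeomorphism $\Theta$ of $W$, equal to the identity near $A$, such that $e\Theta$ is a $\Gamma$-map near $A\cup B$. We may take $\Theta$ arbitrarily close to the identity.*

*Proof.* Write $B$ as a finite union of compact pieces, each of which lies in a chart and has its image in a chart. This remains true after small changes to $e$. So we may treat the pieces one at a time, and assume that there is only one.

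Choose compact sets with $A\subset\operatorname{int}A_1$, $\ A_1\subset\operatorname{int}A_2$, $\ B\subset\operatorname{int}B'$ and $B'\subset\operatorname{int}B''$. Do this so that $e$ is a $\Gamma$-map near $A_2$, and $B''$ and its image still lie in the two charts.

By Lemma 6.2 there is a $\Gamma$-embedding $\gamma$, defined near $B''$, that equals $e$ near $A_2\cap B''$ and is as close as we like to $e$ on $B''$. In particular, $\gamma B''\subset eW$.

Let $\theta$ be the identity on $A_2$ and $e^{-1}\gamma$ on $B''$. Restrict it to a fixed open $O\supset A_1\cup B'$ with compact closure in $\operatorname{int}A_2\cup\operatorname{int}B''$. When $\theta$ is close enough to the identity, two points with the same image both lie in $A_2$ or both lie in $B''$. So $\theta$ is an embedding.

By Theorem 2.1, it agrees on $A_1\cup B'$ with a small homeomorphism $\Theta$. Then $e\Theta$ is $e$ on $A_1$ and $\gamma$ on $B'$. □

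**Theorem 6.4.** *Homeomorphic $\Gamma$-manifolds are $\Gamma$-homeomorphic.*

*Proof.* Let $e_0:W\to W'$ be a homeomorphism, let $(L_k)$ and $(L'_k)$ be compact exhaustions of $W$ and $W'$, and put $A_0=\emptyset$.

Suppose that the homeomorphism $e_k$ is a $\Gamma$-map near $A_k$. Let $A_{k+1}$ be a compact neighbourhood of $A_k\cup L_k\cup e_k^{-1}L'_k$. Lemma 6.3 gives $e_{k+1}=e_k\Theta$ that agrees with $e_k$ on $A_k$ and is a $\Gamma$-map near $A_{k+1}$. By taking $\Theta$ small, we also have $L'_k\subset e_{k+1}A_{k+1}$.

The union of the $e_k|A_k$ is a bijective $\Gamma$-map $W\to W'$. □

**Theorem 6.5.** *Every $n$-manifold has a $\Gamma$-atlas. For $X_Z$ with $Z\in\mathcal M_n$, it may be chosen as a Borel function of $Z$.*

*Proof.* Let $(\varphi_j)$ be the charts from Proposition 5.4, and put $t_j=2+2^{-j}$. We shall define $\psi_j=\varphi_j\Theta_j$, where $\Theta_j$ is a homeomorphism of $\mathbb R^n$. The restrictions of $\psi_0,\dots,\psi_j$ to $\operatorname{int}I_{t_j}$ are to form a $\Gamma$-atlas on the union $X_j$ of their images. We start with $\Theta_0=\mathrm{id}$.

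For $j\ge1$, put $L=\bigcup_{i<j}\psi_iI_{t_j}$, which is a compact subspace of $X_{j-1}$. We look for the closure $C$ of a figure and a homeomorphism $\Theta$ such that

(a) $\varphi_j\Theta(I_3\setminus\operatorname{int}C)$ misses $L$;

(b) $\Theta^{-1}I_1\subset\operatorname{int}I_2$;

(c) $C$ is covered by finitely many boxes $D$, for each of which there are $i<j$ and $\gamma\in\Gamma$, defined on $D$, with $\gamma D\subset\operatorname{int}I_{t_{j-1}}$ and $\varphi_j\Theta=\psi_i\gamma$ on $C\cap D$.

Such a pair exists. Put $W=\varphi_j^{-1}X_{j-1}$ and $B=I_4\cap\varphi_j^{-1}L$, and choose $C\subset W$ with $B\subset\operatorname{int}C$. Apply Lemma 6.3 to $\varphi_j:W\to X_{j-1}$ and the compact set $C$, and extend $\Theta$ by the identity outside $W$. This gives (c). We obtain (a) and (b) by making $\Theta$ move points by less than both $1$ and the distance from $B$ to $\mathbb R^n\setminus\operatorname{int}C$.

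Any such $\Theta$ will serve as $\Theta_j$. By (a), the new restricted chart only meets the earlier restricted ones at points of $\operatorname{int}C$. By (c), the transitions there are $\Gamma$-maps. In the end, the restrictions of all of the $\psi_j$ to $\operatorname{int}I_2$ form a $\Gamma$-atlas, and they cover $X_Z$ by (b).

It remains to choose $\Theta_j$ in a Borel way. In the Polish group of homeomorphisms of $\mathbb R^n$, let $G_C$ be the closed subgroup that fixes $C$ pointwise. Its left cosets have a Borel transversal [Kec95, 12.17]. Multiplying this by a countable dense subset of $G_C$ gives a Borel set $T_C$ that meets each coset in a countable dense set.

For given $Z$ and $C$, condition (c) depends only on the restriction $\Theta|C$, that is, on the coset of $\Theta$. It allows only countably many cosets, because $\Gamma$ is countable. Conditions (a) and (b) are open in $\Theta$. So the set
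$$\{(Z,C,\Theta)\mid\Theta\in T_C\text{ and (a), (b), (c) hold}\}$$
has a non-empty countable section over each $Z$. It is Borel, since $\varphi_j$ and, inductively, the $\psi_i$ are Borel functions of $Z$. The Lusin–Novikov theorem [Kec95, 18.10] therefore provides a Borel choice of $(C,\Theta)$. □

**Remark 6.6.** Building a structure one chart at a time is the usual method of [KS77]. The combination of Theorem 2.1 with separability goes back to Cheeger and Kister's proof that there are countably many compact manifolds [CK70].

Sullivan proved existence and uniqueness for Lipschitz structures when $n\ne4$ [Sul79], and both fail when $n=4$ [DS89]. There are, however, uncountably many Lipschitz germs. We gain countability and dimension 4 by imposing no regularity at all on the members of $\Gamma$.

## 7. The canonical basis

Proposition 1.2 has no converse for arbitrary bases, since a homeomorphism need not take basic subspaces to basic ones. We can now select bases for which it does have one. Iannella and Weinstein [IW] used a Stone-type duality in a similar way, with bases that come from triangulations.

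**Definition 7.1.** A ***cell*** of a $\Gamma$-manifold $X$ with a countable atlas is a subspace $\psi\gamma V$. Here $\psi$ is one of the charts, $\gamma\in\Gamma$, and $V$ is a box whose closure lies in the domain of $\psi\gamma$.

Let $N(X)$ be the countable set of finite unions of cells. It is a basis for $X$, in which $U^a=a$, $\ K^a=\overline a$, $\ 0=\emptyset$ and $+$ is union.

**Lemma 7.2.** *Any $\Gamma$-homeomorphism $e:X\to X'$ induces an isomorphism of abstract bases $N(X)\cong N(X')$.*

*Proof.* Let $\psi\gamma V$ be a cell. Near each point of $\overline V$, the map $e\psi\gamma$ has the form $\psi'\gamma'$. By compactness, $V$ is a finite union of boxes so small that a single such formula holds near the closure of each. So $e$ takes each cell to a finite union of cells, and likewise for $e^{-1}$. The operations and relations are defined topologically, and are therefore preserved. □

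We can now put the pieces together.

**Theorem 7.3.** *For every $n\ge2$, there is a Borel map that assigns to each $Z\in\mathcal M_n$ an abstract basis $N_Z$ for $X_Z$, with underlying set $\mathbb N$, such that*
$$X_Z\text{ and }X_{Z'}\text{ are homeomorphic}\iff N_Z\text{ and }N_{Z'}\text{ are isomorphic.}$$
*Homeomorphism of topological $n$-manifolds is Borel bireducible with isomorphism of countable graphs.*

*Proof.* Give $X_Z$ the atlas from Theorem 6.5 and take $N(X_Z)$. The implication $\Rightarrow$ is Theorem 6.4 and Lemma 7.2, whilst $\Leftarrow$ is Proposition 1.2.

The members of $N(X_Z)$ are named by finite sets of triples $(j,\gamma,V)$, and the set of names does not depend on $Z$. For each name $a$, the compact set $K^a\subset Q$ is a Borel function of $Z$, so $\perp$ is Borel. Shrinking the boxes exhausts $U^b$ by compact sets, each inside the interior of the next, which are also Borel in $Z$. We have $a\prec b$ iff $K^a$ lies in one of them, so $\prec$ is Borel too.

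Two names $a$ and $b$ denote the same subspace iff $\forall d\,(d\prec a\Leftrightarrow d\prec b)$. By keeping the first name for each subspace, we transfer the infinite structure $N(X_Z)$ to $\mathbb N$ in a Borel way. This reduces homeomorphism to isomorphism of countable structures, and so of graphs.

The opposite reduction is the familiar one using ends. By Camerlo and Gao [CG01], graph isomorphism reduces to homeomorphism of non-empty closed subsets $C$ of the Cantor set. Place this set in $\mathbb R\subset\mathbb R^2\subset\mathbb R^n\subset S^n$, and send $C$ to the connected manifold $S^n\setminus C$. This is $X_Z$ for
$$Z=\{\tfrac12d(z,C)\cdot(1,z)\mid z\in S^n\subset\mathbb R^{n+1}\},$$
which depends continuously on $C$.

The space of ends of $S^n\setminus C$ is $C$, so the manifold determines $C$ up to homeomorphism. Conversely, any homeomorphism $C\to C'$ extends to the plane [Moi77, Chapter 13]. It then extends to $\mathbb R^n$ by taking a product, and so to $S^n$. □

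**Corollary 7.4.** *For every $n\ge2$, open subsets of $\mathbb R^n$ up to homeomorphism are classifiable by countable structures. So are Cantor sets in $S^n$, however wild, up to ambient homeomorphism.*

*Proof.* The formula for $Z$ above applies to the complement of any non-empty closed proper subset of $S^n$. This gives the first statement. If $C$ is a Cantor set then $S^n$ is the end compactification of $S^n\setminus C$. So two Cantor sets are ambiently homeomorphic iff their complements are homeomorphic. □

**Remark 7.5.** Several questions remain.

(a) The isomorphism type of $N(X)$ is canonical once $\Gamma$ has been fixed, but Lemma 6.2 does not single out a particular $\Gamma$.

(b) We have the exact Borel level of $\mathcal C_n$, but have only placed $\mathcal M_n$ between $\mathbf\Pi^0_3$ and $\mathbf\Pi^0_4$. The obstacle is that Lemma 3.8 needs its target to lie in a sphere, whereas Proposition 3.7 allows any manifold.

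(c) We have not shown that the arithmetical bound in Theorem 5.2 is exact for $n\le4$.

(d) We have not treated manifolds with boundary.
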